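\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\zs}{\mathring z}
\newcommand{\zp}{\dot z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Phase coexistence in the Asakura--Oosawa model\\ with polymers smaller than the colloids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Asakura--Oosawa model of hard spheres in an ideal gas of particles has a first-order phase transition in every dimension $d\ge2$, for all particle-to-sphere size ratios above a threshold that is strictly smaller than one. At each large particle activity there is one sphere activity at which the sphere density jumps from an exponentially small value to almost the closest-packing density, and two Gibbs measures coexist there. The proof uses no symmetry between the phases, no mean-field limit and no expansion of the dense phase. Its main ingredient is a Peierls estimate obtained by inserting a droplet into an independent sample of a Gibbs measure.
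\end{abstract}

\section{Introduction}

In the model of S. Asakura, F. Oosawa and A. Vrij~\cite{AO,Vrij}, colloids are hard spheres of radius $\mathring r$. Polymers are particles of radius $\dot r$, which may overlap one another but not the spheres. Although all forces are repulsive, the particles induce an attraction between the spheres, called the depletion interaction. The Asakura--Oosawa (AO) model is the standard explanation of why a colloidal suspension separates into two phases when enough polymer is added~\cite{LT}.

Its mathematical study is recent. A cluster expansion at low sphere density is given in~\cite{JT}. Diffusion dynamics were built in~\cite{FKRZ} for finitely many spheres, and by M. Fradon and A. Zass~\cite{FZ} for infinitely many. The latter authors work with $\dot r<\mathring r$. They show that every Gibbs measure is reversible for their dynamics, and they describe the regimes of low and of high sphere activity. They also record the conjecture that the Gibbs measure fails to be unique at sufficiently large activities. The aim of the present paper is to prove non-uniqueness for a range of size ratios that includes particles smaller than the spheres, and to locate the transition.

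\medbreak

Few phase transitions are known in the continuum. D. Ruelle's proof~\cite{Ruelle71} for the Widom--Rowlinson model uses the symmetry between the two species, as does~\cite{CCK}. Pirogov--Sinai theory removes the need for symmetry when both phases are close to explicit reference systems, such as ideal gases~\cite{BKL} or the saturated phases of D. Dereudre and C. Renaud-Chan~\cite{DRC}. Liquid--vapour transitions have been proved near the mean-field limit, with a four-body repulsion~\cite{LMP,PT} or with an interaction adapted to a fixed partition of space~\cite{HJLP}. Radial pair potentials with a transition have also been constructed for that purpose~\cite{OAI}.

None of these settings covers the AO model when $\dot r$ and $\mathring r$ are comparable. The interaction has short range, the species are not symmetric, and the dense phase is a hard-sphere system near closest packing. No expansion or mixing property is available for such a system, and in most dimensions even its ground states are unknown. We therefore argue in a way that never describes the dense phase.

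\medbreak

Section~\ref{sec:packings} contains two geometric lemmas on random packings. They are used in Section~\ref{sec:droplet} to bound the weight of a droplet. In Section~\ref{sec:transition} we deduce the phase transition.

\subsection{Configurations and Gibbs measures}

Let $d\ge2$ and take $\mathring r=1$ as the unit of length. We write $q=\dot r/\mathring r$ for the size ratio and $R=1+q$ for the depletion radius. A \emph{packing} is a set $X\subset\R^d$ whose points are at mutual distance at least $2$. We denote by $\rho^*$ the largest number of points per unit volume of a packing, by $B(x,s)$ the open ball, by $|\cdot|$ volume and by $\#$ cardinality. Set
\[
 \B_s(X)=\bigcup_{x\in X}B(x,s).
\]
An allowed configuration is a packing $X$ of sphere centres, together with a locally finite set of particle centres outside $\B_R(X)$. A probability measure on allowed configurations belongs to $\mathcal G_{\zs,\zp}$ if, in each bounded set and given the outside, it is the law of two independent Poisson processes of intensities $\zs$ and $\zp$, conditioned on the whole configuration being allowed.

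Given the spheres, the particles form a Poisson process outside $\B_R(X)$ and can be integrated out. As in~\cite[Section 4.1]{FZ}, this identifies $\mathcal G_{\zs,\zp}$ with the Gibbs measures on packings for the weight
\[
 e^{-\beta H(X)}\,dX,\qquad H(X)=|\B_R(X)|-\lambda\,\#X,\qquad \beta=\zp,\quad \zs=e^{\beta\lambda}.
\]
Here $dX=\sum_n\frac1{n!}dx_1\cdots dx_n$ is the Lebesgue--Poisson measure. The \emph{weight} of a set of finite packings is the integral of $e^{-\beta H}$ over it. The pressure is
\[
 p(\lambda)=\lim_{V\uparrow\R^d}\frac1{|V|}\log\int_{\text{packings }X\subset V}e^{-\beta H(X)}\,dX ,
\]
the limit being taken along cubes.

We use the following standard facts on finite-range interactions, see~\cite{Ruelle69,Georgii,Dereudre}. The pressure exists and is convex. The sphere intensities of the stationary Gibbs measures form the interval $\beta^{-1}[p'(\lambda-),p'(\lambda+)]$. Mixtures of Gibbs measures are Gibbs measures. So are the ergodic components of a Gibbs measure that is invariant under $\R^d$ or under a lattice.

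\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\eta\in(0,\frac14)$. There exist $q_0=q_0(d,\eta)<1$ and $c=c(d)>0$ with the following property. Call a stationary Gibbs measure \emph{dilute} if its sphere intensity is at most $e^{-c\zp}$, and \emph{dense} if it is at least $(1-\eta)\rho^*$. For every $q>q_0$ and every $\zp\ge\zp_0(d,\eta,q)$ there is an activity $\zs_{\rm c}$, with
\[
 \Big|\frac{\rho^*\log\zs_{\rm c}}{\zp}-1\Big|\le\eta,
\]
such that:
\begin{itemize}
\item[(i)] for $\zs<\zs_{\rm c}$, every stationary measure in $\mathcal G_{\zs,\zp}$ is dilute;
\item[(ii)] for $\zs>\zs_{\rm c}$, every stationary measure in $\mathcal G_{\zs,\zp}$ is dense;
\item[(iii)] for $\zs=\zs_{\rm c}$, every ergodic measure in $\mathcal G_{\zs,\zp}$ is dilute or dense, and both kinds exist.
\end{itemize}
In particular $\operatorname{Card}(\mathcal G_{\zs_{\rm c},\zp})>1$, and the pressure is not differentiable at $\zs_{\rm c}$.
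\end{theorem}

\begin{remark}
For $q\ge1$ the theorem applies with every $\eta$. Thus, as $\zp\to\infty$, we have $\log\zs_{\rm c}\sim\zp/\rho^*$, and the jump of the density tends to $\rho^*$. For $q_0<q<1$, the results of~\cite{FZ} apply, and both coexisting measures are reversible for the two-type diffusion constructed there.
\end{remark}

\begin{remark}
The threshold $q_0$ comes from a compactness argument. It is not explicit, and our proof places it close to $1$. The conjecture remains open for small ratios, in particular for $q\le\frac2{\sqrt3}-1$, where the depletion interaction is a pair potential. We make no claim about crystalline order in the dense phase.
\end{remark}

\subsection{Strategy of proof}

\textbf{Step 1: A reference measure.}
We define $\zs_{\rm c}$ as an activity at which some isometry-invariant Gibbs measure $\nu$ has intensity $\rho^*/2$. The task is then to show that $\nu$ is a mixture of a dilute and a dense phase.

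\medbreak
\textbf{Step 2: Insertion of a droplet.}
Let $X$ be a finite droplet and let $Y$ be an independent sample of $\nu$. Insert $X$ into $Y$ and delete the points of $Y$ in $\B_2(X)$. Since $\nu$ is a Gibbs measure, this cannot lower the mean free energy, which gives an upper bound on the weight of the droplet. The volume term of the bound is exactly the pressure. The surface term compares $\B_2(X)$ with $\B_R(X)$. It is favourable for $q>1$, vanishes at $q=1$, and has the wrong sign for $q<1$.

\medbreak
\textbf{Step 3: Improving the insertion.}
To pass below $q=1$ we need an additional gain of surface order. Where the droplet borders a large empty ball, with positive probability one or two of its spheres can be exchanged for a larger number of the deleted spheres of $Y$. Where it is porous instead, a stability inequality for packings shows that it has excess energy.

\medbreak
\textbf{Step 4: Large contours are rare.}
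We combine the droplet bound with a truncated expansion in the manner of M. Zahradn\'ik~\cite{Z}, applied to the dilute phase only. This shows that large contours have exponentially small density in every stationary Gibbs measure at $\zs_{\rm c}$, so no ergodic one has an intermediate intensity. The last deduction is a forbidden gap argument as in~\cite{BK}, with the droplet bound in the place of chessboard estimates.

\section{Two lemmas on random packings}\label{sec:packings}

From now on $c$ and $C$ are positive constants that depend only on $d$. A random packing $X$ is \emph{invariant} if its law is invariant under all isometries. We write $\rho(X)$ for its intensity and set
\[
 \theta_s(X)=P\big(0\in\B_s(X)\big),\qquad \Delta(X)=\theta_2(X)-\rho(X)/\rho^* .
\]

\subsection{Porous packings are not optimal}

The inequality $\Delta\ge0$ is a stationary form of a classical bound on parametric densities, see~\cite{BHW}. We need a stability version of it.

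\begin{lemma}\label{lem:porous}
Every invariant random packing satisfies $\Delta\ge0$. For all $s>2$ and $\alpha>0$ there is $\kappa(s,\alpha)>0$ such that $\theta_s-\theta_2\ge\alpha$ implies $\Delta\ge\kappa(s,\alpha)$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_k$ be independent copies of $X$. Put $\varphi=1-\theta_2$ and $\Sigma_k=1+\varphi+\dots+\varphi^{k-1}$. The set
\[
 \bigcup_{i\le k}\Big(X_i\setminus\bigcup_{j<i}\B_2(X_j)\Big)
\]
is a packing of intensity $\rho\Sigma_k$. Letting $k\to\infty$ gives $\rho\le\rho^*\theta_2$, that is, $\Delta\ge0$.

Assume now that $\theta_s-\theta_2\ge\alpha$, so that $\varphi\ge\alpha$. Fix an integer $m\ge4^d\rho^*+2$ and distinct points $y_1,\dots,y_m\in B(0,1)$. The function
\[
 f(y)=P\big(0\notin\B_2(X),\ y\in\B_2(X)\big)
\]
is radial and subadditive, and $\int_{B(0,s+2)}f\ge\alpha|B(0,2)|$. Since $d\ge2$, every vector of $B(0,s+2)$ is a sum of a bounded number of vectors of length $|y_i-y_j|$, for any $i\ne j$. Hence $f(y_i-y_j)\ge\gamma$ for some $\gamma=\gamma(s,\alpha)>0$. Choose $k$ with $m^2(1-\gamma)^k\le1$.

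For each $v\in4\Z^d$, add to the above packing one of the points $v+y_i$ lying outside $\bigcup_{j\le k}\B_2(X_j)$, if there is one. The result is still a packing. By Bonferroni's inequality, a point is added at $v$ with probability at least
\[
 m\varphi^k-m^2(\varphi-\gamma)^k\ge(m-1)\varphi^k .
\]
Therefore
\[
 \rho\Sigma_k+(\rho^*+4^{-d})\varphi^k\le\rho^*=\rho^*(\theta_2\Sigma_k+\varphi^k),
\]
which gives $k\rho^*\Delta\ge4^{-d}\alpha^k$.
\end{proof}

\subsection{Exchanging spheres at a free surface}

\begin{definition}
Let $X$ and $Y$ be packings. A point $x\in X$ is \emph{$M$-exposed} if $|y-x|=\dist(y,X)=M$ for some $y\in\R^d$. An \emph{exchange at $x$} is a pair of sets
\[
 \xi\subset X\cap B(x,3),\qquad \xi'\subset Y\cap\big(\B_2(\xi)\setminus\B_2(X\setminus\xi)\big),\qquad\text{with }\#\xi'=\#\xi+1 .
\]
\end{definition}

In the packing $X\cup(Y\setminus\B_2(X))$ one can replace $\xi$ by $\xi'$, and this gains one sphere. The next lemma is proved in Appendix~\ref{app:exchange}.

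\begin{lemma}\label{lem:exchange}
There are $M\ge3$ and $c_0,\Delta_0>0$, depending only on $d$, such that the following holds. Let $x$ be an $M$-exposed point of a deterministic packing $X$. Let $Y$ be an invariant random packing with $\rho(Y)=\rho^*/2$ and $\Delta(Y)\le\Delta_0$. Then an exchange at $x$ exists with probability at least $c_0$.
\end{lemma}

We fix this $M$ and say simply \emph{exposed}.

\section{The weight of a droplet}\label{sec:droplet}

The small parameter of the proof is
\[
 \eps=(2-R)_++1/\beta .
\]
We will choose $\delta\in(0,\frac12)$ small, then a length $T$ large, and then require $\eps\le\eps_0$. The numbers $\delta$, $T$ and $\eps_0$ depend only on $d$, $\eta$ and $R_0=\max(R,2)$. In particular they do not depend on $q$ when $q\le1$. Thus $\eps\le\eps_0$ holds for all $q$ above some $q_0<1$ and all sufficiently large $\beta$.

\subsection{The reference measure}

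If a random configuration in a bounded set $V$ has density $f$ with respect to $dX$, its entropy is $h=-E\log f$. It is at most $|V|$, because $dX$ has total mass $e^{|V|}$. Conditional entropies are defined with conditional densities. They satisfy the chain rule and decrease under further conditioning.

Let $Y$ be a sample of any Gibbs measure. As the cube $V$ grows, with all parameters fixed,
\begin{equation}\label{eq:density}
 Y\cap V\text{ has a density bounded by }\exp\big(-\beta H(X)-p|V|+o(|V|)\big).
\end{equation}
Indeed, the outside spheres lower the energy by at most a surface term. Moreover, the conditional partition function is at least the free one of the cube $V$ shrunk by $2$.

For a stationary Gibbs measure let $u=\theta_R-\lambda\rho$, so that $EH(Y\cap V)=u|V|+o(|V|)$. Taking the expectation of the logarithm in~\eqref{eq:density} and using $h\le|V|$, we obtain
\begin{equation}\label{eq:pu}
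 p+\beta u\le1 .
\end{equation}

\begin{lemma}\label{lem:reference}
There is a value $\lambda_{\rm c}$ at which some invariant Gibbs measure $\nu$ has intensity $\rho^*/2$. There is a function $\omega=\omega(\eps)\ge\eps$, depending only on $d$ and tending to $0$ with $\eps$, such that every invariant Gibbs measure at $\lambda_{\rm c}$ satisfies
\[
 |\lambda_{\rm c}-1/\rho^*|\le\omega,\qquad |u|\le\omega,\qquad \Delta\le\omega .
\]
\end{lemma}

\begin{proof}
The empty packing gives $p\ge0$. For $0<\rho'<\rho^*$, take a periodic packing of intensity $\rho'$ without contacts, and let each point move in a small ball. This gives $p\ge\beta(\lambda\rho'-1)-C_{\rho'}$. Hence $p(\lambda)-\beta\lambda\rho^*/2$ has a minimiser $\lambda_{\rm c}$. At $\lambda_{\rm c}$ there is a stationary Gibbs measure of intensity $\rho^*/2$, and we let $\nu$ be its average over the orthogonal group.

Since $\theta_R\ge\theta_2-C\eps$, inequality~\eqref{eq:pu} gives, for any invariant Gibbs measure at $\lambda_{\rm c}$,
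\begin{equation}\label{eq:sandwich}
 \Delta+(1/\rho^*-\lambda_{\rm c})\rho-C\eps\ \le\ u\ \le\ \eps+\min\big(0,\ 1-\lambda_{\rm c}\rho'+C_{\rho'}\eps\big).
\end{equation}
For $\nu$ this yields $1-\lambda_{\rm c}\rho^*\le C\eps$ and $\lambda_{\rm c}(\rho'-\rho^*/2)\le\frac12+(C+C_{\rho'})\eps$. As $\rho'$ is arbitrary, $\lambda_{\rm c}\to1/\rho^*$ when $\eps\to0$. The bounds on $u$ and $\Delta$ now follow from~\eqref{eq:sandwich} and $\Delta\ge0$.
\end{proof}

In the rest of the proof $\lambda=\lambda_{\rm c}$, unless stated otherwise.

\subsection{Coarse graining}

We give $\Z^d$ the sup-distance, and call two sites adjacent if they are at distance $1$. For $A\subset\Z^d$, let $\partial A$ be the set of sites of $A$ adjacent to $A^c$. Put $Q_i=Ti+[-T/2,T/2)^d$ and $\widehat A=\bigcup_{i\in A}Q_i$. We take $T\ge M+8R_0$.

\begin{definition}
Given a packing $X$, a cube $Q=Q_i$ is
\begin{itemize}
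\item \emph{empty} if $X\cap Q=\emptyset$;
\item \emph{covered} if $|Q\setminus\B_2(X)|\le\delta T^d$;
\item \emph{porous} if $|Q\cap\B_M(X)\setminus\B_2(X)|\ge\frac\delta2T^d$.
\end{itemize}
A site $i$ is \emph{void} if all cubes $Q_j$ with $\|j-i\|_\infty\le3$ are empty, \emph{full} if they are all covered, and \emph{incorrect} otherwise. We call this the \emph{status} of $i$.
\end{definition}

For large $T$ a covered cube is not empty, so void and full sites are never adjacent. The status of a site depends only on the points in the cubes within distance $4$ of it.

Let $\kappa_1=\frac12\kappa(M,\delta/4)$. For large $T$, every porous cube satisfies
\begin{equation}\label{eq:porouscube}
 |Q\cap\B_2(X)|-\#(X\cap Q)/\rho^*\ge\kappa_1T^d .
\end{equation}
To see this, repeat $X\cap Q$ with period $T+2$, apply a uniform random translation and orthogonal map, and use Lemma~\ref{lem:porous}. The volumes involved change by at most $CT^{d-1}$.

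For disjoint finite sets $\Gamma,F\subset\Z^d$, a \emph{$(\Gamma,F)$-droplet} is a packing for which the sites of $\Gamma$ are incorrect, the sites of $\partial F$ are full, and the sites outside $\Gamma\cup F$ are void. Nothing is required in the interior of $F$. Let $D(\Gamma,F)$ be the weight of all $(\Gamma,F)$-droplets, and let $\bar p=pT^d$. The following estimate is the core of the paper.

\begin{proposition}\label{prop:droplet}
There is $c_1=c_1(d)>0$ such that, with $\tau=c_1\beta$ and for all $\Gamma$ and $F$,
\[
 D(\Gamma,F)\le\exp\big(\bar p\,\#F-\tau\,\#\Gamma\big).
\]
\end{proposition}

Fix $\Gamma$ and $F$ with $D(\Gamma,F)>0$. Let $X$ be a random $(\Gamma,F)$-droplet with density $e^{-\beta H}/D(\Gamma,F)$, and let $Y$ be an independent sample of $\nu$. Until the end of this section, $\rho$, $\theta_R$ and $u$ refer to $\nu$. Note that $\B_2(X)\subset\widehat\Gamma\cup\widehat F$, and that every site of $F^c$ adjacent to $F$ belongs to $\Gamma$.

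\subsection{The insertion inequality}

An \emph{insertion rule} is a measurable choice of a packing $Z\subset X\cup Y$ such that $Z=X$ in $\widehat F$, $Z=Y$ outside $\widehat\Gamma\cup\widehat F$, and $Z\cap\widehat\Gamma$ depends only on $X$ and $Y\cap\widehat\Gamma$. Since $Z$ and $Y$ differ in a bounded set, the difference $H(Z)-H(Y)$ is well defined.

\begin{lemma}\label{lem:insertion}
For every insertion rule,
\[
 \log D(\Gamma,F)\le(p+\beta u)|\widehat F|+C|\widehat\Gamma|+\beta\,E\big[H(Z)-H(Y)-H(X)\big].
\]
\end{lemma}

\begin{proof}
Let $Y_F$, $Y_\Gamma$ and $Y_{\rm o}$ be the parts of $Y$ in $\widehat F$, in $\widehat\Gamma$ and outside both, and let $Z'=Z\setminus Y_{\rm o}$. All the densities below are bounded, so all entropies are finite. Given $Y_{\rm o}$, the conditional Gibbs law maximises entropy minus $\beta$ times mean energy. Hence
\begin{equation}\label{eq:gibbs}
 h(Z'\,|\,Y_{\rm o})\le h(Y_\Gamma\,|\,Y_{\rm o})+h(Y_F\,|\,Y_\Gamma,Y_{\rm o})+\beta\,E\big[H(Z)-H(Y)\big].
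\end{equation}

We first bound the left-hand side from below. The pair $(X,Y_\Gamma)$ is determined by $Z'$, the two sets of discarded points, and the origin of each point of $Z'\cap\widehat\Gamma$. All discarded points lie in $\widehat\Gamma$. The identity $\int\sum_{\xi\subset X}g(\xi,X\setminus\xi)\,dX=\iint g(\xi,\xi')\,d\xi\,d\xi'$ therefore gives, for any $g\ge0$ supported on packings,
\[
 \iint g(Z')\,dX\,dY_\Gamma\le e^{2|\widehat\Gamma|}\int2^{\#(\xi\cap\widehat\Gamma)}g(\xi)\,d\xi\le e^{C|\widehat\Gamma|}\int g(\xi)\,d\xi .
\]
Take for $g$ the conditional density of $Z'$ given $Y_{\rm o}$, and let $f$ be that of $(X,Y_\Gamma)$. Jensen's inequality gives $E\log\big(g(Z')/f(X,Y_\Gamma)\big)\le C|\widehat\Gamma|$, that is,
\begin{equation}\label{eq:entropyZ}
 h(Z'\,|\,Y_{\rm o})\ge h(X)+h(Y_\Gamma\,|\,Y_{\rm o})-C|\widehat\Gamma| .
\end{equation}

Next, order $\Z^d$ lexicographically, and let $h_0$ be the entropy of $Y\cap Q_0$ given $Y$ in all earlier cubes. The chain rule and stationarity give $h(Y_F\,|\,Y_\Gamma,Y_{\rm o})\le h_0\,\#F$. For a large lattice cube $\Lambda$ they give
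\[
 h_0\,\#\Lambda\le h(Y\cap\widehat\Lambda)\le\big(p+\beta u+o(1)\big)|\widehat\Lambda| ,
\]
where the last step is the finite-volume variational inequality with free boundary condition. Thus
\begin{equation}\label{eq:entropyY}
 h(Y_F\,|\,Y_\Gamma,Y_{\rm o})\le(p+\beta u)|\widehat F| .
\end{equation}
Since $\log D(\Gamma,F)=h(X)-\beta EH(X)$, the lemma follows from~\eqref{eq:gibbs}--\eqref{eq:entropyY}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:droplet}: a gain of surface order}

For $i\in\Gamma$ put $g_i=\delta^{1-1/d}T^{d-1}$ if $i$ is adjacent to $F$, and $g_i=1$ otherwise. For large $T$ we have $1\le g_i\le T^{d-1}$. Let $n$ be the number of sites of $\Gamma$ adjacent to $F$.

\begin{lemma}\label{lem:witness}
Let $X$ be a $(\Gamma,F)$-droplet. To each $i\in\Gamma$ one can assign either a porous cube contained in $\widehat\Gamma$, or at least $c\,g_i$ exposed points of $X$. The assigned objects lie at distance at least $2T-M$ from $\widehat F$, and each is assigned to at most $9^d$ sites.
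\end{lemma}

\begin{proof}
Consider the $7^d$ cubes within distance $3$ of $i$. They are neither all covered nor all empty. If one of them is covered, choose two that share a face, with $Q_j$ not covered and $Q_{j'}$ covered. This case occurs whenever $i$ is adjacent to $F$. If none is covered, let $Q_j=Q_{j'}$ be one that is not empty.

The site $j$ is at distance at least $4$ from $F$. Otherwise it would be within distance $3$ of $\partial F$: follow a shortest path from $j$ to $F$ if $j\notin F$, and from $j$ to $i$ if $j\in F$. Then $Q_j$ would be covered. So the box $K=Q_j\cup Q_{j'}$ is at distance at least $2T$ from $\widehat F$.

If $Q_j$ is porous, we assign it to $i$. In that case $j$ is not void, so $j\in\Gamma$.

If $Q_j$ is not porous, then $|K\setminus\B_M(X)|\ge\frac\delta2T^d$. Since $K$ contains a point of $X$, it meets the boundary of $\B_M(X)$. This boundary lies in the union of the spheres of radius $M$ around the exposed points, so at least one exposed point is within distance $M$ of $K$. If $Q_{j'}$ is covered, then also $|K\cap\B_M(X)|\ge\frac12T^d$. By the relative isoperimetric inequality in $K$, the boundary of $\B_M(X)$ then has area at least $c\,\delta^{1-1/d}T^{d-1}$ in $K$. Each exposed point contributes at most $C$ to this area. We assign to $i$ all exposed points within distance $M$ of $K$.

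Every object assigned to $i$ lies in a cube within distance $4$ of $i$, which gives the last claim.
\end{proof}

\textbf{The basic insertion.}
For $t>0$ let $\Phi_t=\{y:\dist(y,\widehat F)<t\}$. Fix $t\in[T/4,T/2]$ and set
\[
 U=\B_2(X)\cup\Phi_t,\qquad Z_0=X\cup(Y\setminus U),\qquad W=\B_R(X)\cup\big(\B_R(Y)\setminus\Phi_{t-R}\big).
\]
Then $Z_0$ is an insertion rule, and $\B_R(Z)\subset W$ for every $Z\subset X\cup(Y\setminus\Phi_t)$. Define
\[
 J=\int\big(\mathbf 1_W-\mathbf 1_{\B_R(Y)}\big)-\lambda\big(\#X-\#(Y\cap U)\big),
\]
which is an upper bound for $H(Z_0)-H(Y)$. Write $E_Y$ for the expectation with $X$ fixed. By stationarity of $Y$,
\begin{align*}
 E_YJ&=H(X)-\theta_R\,|\B_R(X)\cup\Phi_{t-R}|+\lambda\rho\,|U|\\
 &\le H(X)-u\,|U|+\big|U\setminus(\B_R(X)\cup\Phi_{t-R})\big| .
\end{align*}
We have $\widehat F\subset U\subset\widehat F\cup\widehat\Gamma$, $|u|\le\omega$ and $|\widehat\Gamma\cap\B_2(X)\setminus\B_R(X)|\le C\eps|\widehat\Gamma|$. Therefore
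\begin{equation}\label{eq:basic}
 E_YJ-H(X)\le-u|\widehat F|+C\omega|\widehat\Gamma|+L_t,\qquad L_t=\big|(\Phi_t\setminus\Phi_{t-R})\setminus\B_2(X)\big| .
\end{equation}
The shell $\Phi_t\setminus\Phi_{t-R}$ lies in the $n$ cubes of $\Gamma$ adjacent to $F$, and these are covered. A given point belongs to the shell for a set of $t$ of length at most $R$. Hence
\begin{equation}\label{eq:loss}
 \frac4T\int_{T/4}^{T/2}L_t\,dt\le4R_0\,\delta\,T^{d-1}n .
\end{equation}
We now improve $Z_0$ in two different ways. Let $N_1$ and $N_2$ be the total numbers of exposed points and of porous cubes assigned in Lemma~\ref{lem:witness}. They depend only on $X$.

\medbreak
\textbf{First rule: exchanges.}
Among the assigned exposed points, select at least $cN_1$ at mutual distance at least $10$. At each selected point, perform one exchange if there is any, and call the result $Z_1$.

The sets $\xi$ and $\xi'$ of different selected points are disjoint. The restored points belong to $Y$ and are at distance at least $2$ from the remaining points of $X$, so $Z_1$ is a packing. All exchanges take place in $\widehat\Gamma\setminus\Phi_t$. Thus $Z_1$ is an insertion rule and $\B_R(Z_1)\subset W$. Each exchange adds one sphere. For small $\eps$, Lemma~\ref{lem:reference} gives $\lambda\ge1/(2\rho^*)$ and $\Delta(Y)\le\Delta_0$. By Lemma~\ref{lem:exchange},
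\begin{equation}\label{eq:gain1}
 E_Y\big[H(Z_1)-H(Y)\big]\le E_YJ-cN_1 .
\end{equation}

\medbreak
\textbf{Second rule: emptying porous cubes.}
Let $Z_2$ be obtained from $Z_0$ by deleting all points in the assigned porous cubes. It is an insertion rule. In each such cube $Q$, the set $\B_R(Z_2)$ has volume at most $2dRT^{d-1}$. So $Q$ lowers the bound $J$ by at least
\[
 |W\cap Q|-\lambda\,\#(Z_0\cap Q)-2dRT^{d-1}.
\]
Since $Q$ is disjoint from $\Phi_t$,
\begin{align*}
 E_Y|W\cap Q|&\ge|Q\cap\B_2(X)|+\theta_R\,|Q\setminus\B_2(X)|-C\eps T^d,\\
 E_Y\#(Z_0\cap Q)&=\#(X\cap Q)+\rho\,|Q\setminus\B_2(X)| .
\end{align*}
By~\eqref{eq:porouscube} and Lemma~\ref{lem:reference}, the mean gain from $Q$ is at least $(\kappa_1-C\omega)T^d-2dR_0T^{d-1}$. This exceeds $T^{d-1}$ when $T$ is large and $\eps$ is small. Hence
\begin{equation}\label{eq:gain2}
 E_Y\big[H(Z_2)-H(Y)\big]\le E_YJ-T^{d-1}N_2 .
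\end{equation}

\medbreak
\textbf{Conclusion.}
By Lemma~\ref{lem:witness}, the average of the gains in~\eqref{eq:gain1} and~\eqref{eq:gain2} is at least $c\sum_{i\in\Gamma}g_i$. It is therefore at least
\[
 2c_1\big(\#\Gamma+\delta^{1-1/d}T^{d-1}n\big),
\]
where $c_1>0$ depends only on $d$. Choose $\delta$ so that $4R_0\delta^{1/d}\le2c_1$. The second term then absorbs the loss~\eqref{eq:loss}.

Apply Lemma~\ref{lem:insertion} to $Z_1$ and $Z_2$, use~\eqref{eq:basic}, and average over the two rules and over $t$. The terms $\beta u|\widehat F|$ cancel. Since $1/\beta\le\omega$, we find
\[
 \log D(\Gamma,F)\le\bar p\,\#F+\beta\,(C\omega T^d-2c_1)\,\#\Gamma .
\]
For small $\eps$ we have $C\omega T^d\le c_1$, and the proposition is proved.\qed

\section{Occurrence of the phase transition}\label{sec:transition}

In this section $\tau=c_1\beta$ is larger than a suitable constant depending on $d$.

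\subsection{Contours}

A \emph{solid} is a finite connected subset of $\Z^d$ with connected complement. The \emph{filling} of a finite connected set is the solid obtained by adding the finite components of its complement.

We use the following fact on boundary connectivity~\cite[Lemma 2]{Timar}, valid for our adjacency relation. If $A$ is connected and $K$ is a component of $A^c$, then the sites of $K$ adjacent to $A$ form a connected set. In particular, the inner and the outer boundary of a solid are connected.

For a solid $A$, let $A^-$ be the set of its sites at distance at least $2$ from $\partial A$. If two solids $A,A'$ have boundaries at distance at least $2$, then $A'\subset A^-$, or $A\subset A'^-$, or $\dist(A,A')\ge2$. We also use the isoperimetric bound $\#\partial A\ge(\#A)^{1-1/d}$.

A \emph{contour} of a finite packing is a connected component of its set of incorrect sites. Its \emph{volume} is the cardinality of its filling. For $k\ge1$, let $\Gamma_k$ be the union of the contours of volume at least $k$, and let $I_k$ be the union of the fillings of the other contours.

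Let $K$ be a component of $\Gamma_k^c$. A path in $K$ can avoid each maximal filling in $I_k$ by following its outer boundary. So $K\setminus I_k$ is connected. It contains $\partial K$ and no incorrect site, hence its sites are all void or all full. We say accordingly that $K$ is of void or of full type. Let $F_k$ be the union of the components of full type.

For a finite set $S\subset\Z^d$, let $\Xi(S)$ be the weight of the finite packings all of whose contours have their filling in $S$. Let $\Xi_k(S)$ be the weight of those whose contours, in addition, have volume less than $k$.

\begin{lemma}\label{lem:split}
Let $A$ be a solid. The packings for which all sites outside $A$ are void and $(\Gamma_k,F_k)=(\Gamma,F)$ have weight at most
$D(\Gamma,F)\,\Xi_k\big(A\setminus(\Gamma\cup F)\big)$.
\end{lemma}

\begin{proof}
Let $S=(\Gamma\cup F)^c$, and split the packing into its part $X_1$ outside $\widehat S$ and its part $X_2$ in $\widehat S$. The sites of $\partial S$ are void, so all cubes within distance $3$ of $\partial S$ are empty. Thus $H(X_1\cup X_2)=H(X_1)+H(X_2)$. For $X_1$ alone, the sites of $S$ are void and the other sites keep their status. So $X_1$ is a $(\Gamma,F)$-droplet. For $X_2$ alone, the sites of $S$ keep their status and the other sites are void. So its contours have volume less than $k$, and their fillings lie in $S\cap A$.
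\end{proof}

\subsection{The truncated dilute phase}

We follow the truncation method of~\cite{Z}; see also~\cite[Chapter 7]{FV}. For a solid $A$, let $D(A)$ be the weight of the finite packings for which $A$ is the only maximal filling of a contour. The sites outside the maximal fillings are void. By the same splitting as above, $\Xi(S)$ is the sum of $\prod_jD(A_j)$ over all families of solids in $S$ at mutual distance at least $2$. Put $w(A)=D(A)/\Xi(A^-)$. Iteration gives
\begin{equation}\label{eq:polymer}
 \Xi(S)=\sum\prod_jw(A_j),
\end{equation}
where the sum now runs over the families of solids in $S$ whose \emph{boundaries} are at mutual distance at least $2$. Restricting it to solids with $\#A_j<k$ gives $\Xi_k(S)$.

Call $A$ \emph{stable} if $w(A)\le e^{-\tau\#\partial A/2}$. Let $\Xi^*$ be defined by~\eqref{eq:polymer} with the weights $\min(w(A),e^{-\tau\#\partial A/2})$. A solid is determined by its boundary, which is connected. The cluster expansion~\cite{KP} of $\log\Xi^*$ therefore converges, with terms decaying exponentially in the total size of the boundaries. It yields $p_0\in[0,1]$ such that
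\begin{equation}\label{eq:expansion}
 \big|\log\Xi^*(S)-p_0\,\#S\big|\le\#\partial S\qquad\text{for all finite }S .
\end{equation}
Indeed, the difference involves only clusters in which some solid meets $\partial S$. Since $\Xi^*\le\Xi$, and $\log\Xi(\Lambda)/\#\Lambda\to\bar p$ along cubes, we have
\[
 a:=\bar p-p_0\ge0 .
\]

\begin{lemma}\label{lem:stable}
Every solid $A$ with $a\,(\#A)^{1/d}\le1$ is stable.
\end{lemma}

\begin{proof}
We use induction on $k=\#A$. By the induction hypothesis, $\Xi_k\le\Xi^*$. For a packing counted in $D(A)$, the set $\Gamma_k$ is a single contour $\Gamma\supset\partial A$. There are at most $C^m$ such contours with $m$ sites, and at most $C^m$ choices of $F$ for each. Moreover, $S=A\setminus(\Gamma\cup F)$ satisfies $\#\partial S\le3^dm$. Lemma~\ref{lem:split}, Proposition~\ref{prop:droplet} and~\eqref{eq:expansion} give
\[
 D(A)\le e^{\bar p\,\#A}\sum_{m\ge\#\partial A}e^{-(\tau-C)m}.
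\]
On the other hand, $\Xi(A^-)\ge\Xi^*(A^-)\ge\exp(p_0\,\#A-C\,\#\partial A)$. Since $a\,\#A\le\#\partial A$, we conclude that $w(A)\le e^{-(\tau-C)\#\partial A}$.
\end{proof}

\subsection{Large contours are rare}

Put $\zeta=e^{-\tau/3}$. By Lemmas~\ref{lem:porous} and~\ref{lem:reference}, if $\eps$ is small then every invariant Gibbs measure at $\lambda_{\rm c}$ satisfies
\begin{equation}\label{eq:void}
 P(0\text{ is not void})\le\theta_{4\sqrt d\,T}\le\rho/\rho^*+\eta/2 .
\end{equation}

\begin{proposition}\label{prop:order}
Under every $T\Z^d$-invariant Gibbs measure at $\lambda_{\rm c}$, and for every $j\in\Z^d$,
\[
 P(0\text{ is void and }j\text{ is not})\le2\zeta .
\]
\end{proposition}

\begin{proof}
Let $Y$ be a sample of such a measure and let $\Lambda$ be a large lattice cube. Let $X$ be the part of $Y$ in the cubes $Q_i$ with $\dist(i,\Lambda^c)\ge4$. All sites outside $\Lambda$ are void for $X$. All but $o(\#\Lambda)$ sites of $\Lambda$ have the same status for $X$ and $Y$. The sets $\Gamma_k$, $F_k$, $I_k$ and $S_k=\Lambda\setminus(\Gamma_k\cup F_k)$ refer to $X$.

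Fix $k$ with $a(k-1)^{1/d}\le1$, so that $\Xi_k\le\Xi^*$ by Lemma~\ref{lem:stable}. Combining~\eqref{eq:density}, Lemma~\ref{lem:split}, Proposition~\ref{prop:droplet} and~\eqref{eq:expansion}, we obtain, uniformly in $\Gamma$ and $F$,
\[
 P(\Gamma_k=\Gamma,\ F_k=F)\le\exp\Big(-a\,\#\big(\Lambda\setminus(\Gamma\cup F)\big)-(\tau-C)\,\#\Gamma+o(\#\Lambda)\Big).
\]
Each component of $\Gamma_k$ has at least $k^{1-1/d}\ge\sqrt k$ sites. Given $\Gamma$, there are at most $C^{\#\Gamma}$ choices of $F$. Summing over the components of $\Gamma$ without compatibility constraints gives
\[
 \log E\,e^{a\#S_k+\#\Gamma_k}\le\#\Lambda\sum_{m\ge\sqrt k}e^{-(\tau-C)m}+o(\#\Lambda).
\]
By Jensen's inequality,
\begin{equation}\label{eq:rare}
 a\,E\#S_k+E\#\Gamma_k\le\big(e^{-\tau\sqrt k/2}+o(1)\big)\,\#\Lambda .
\end{equation}
The same bound holds for all smaller values of $k$. Since $\#I_k\le\sum_{m<k}m\,\#\Gamma_m$, it follows that
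\begin{equation}\label{eq:small}
 E\#I_k\le\big(\zeta+o(1)\big)\,\#\Lambda .
\end{equation}

Suppose that $a>0$, and take $k=\lfloor a^{-d}\rfloor+1$. Then $1/a\le k$, so~\eqref{eq:rare} gives $E\#S_k\le(\zeta+o(1))\#\Lambda$. Every void site of $\Lambda$ lies in $S_k\cup I_k$. Hence $P(0\text{ is void})\le2\zeta$. For the measure $\nu$, which has intensity $\rho^*/2$, this contradicts~\eqref{eq:void}. Therefore $a=0$, and~\eqref{eq:rare} and~\eqref{eq:small} hold for every $k$.

Now fix a path from $0$ to $j$, with $\ell$ sites. If $i$ is void and $i+j$ is not, then one of these two sites lies in $I_k$, or the path translated by $i$ meets $\Gamma_k$. Average over $i\in\Lambda$ and let $\Lambda$ grow. This gives
\[
 P(0\text{ is void and }j\text{ is not})\le2\zeta+\ell\,e^{-\tau\sqrt k/2}.
\]
Finally let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Set $\zs_{\rm c}=e^{\beta\lambda_{\rm c}}$. The estimate on $\log\zs_{\rm c}$ follows from Lemma~\ref{lem:reference}.

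Consider first a $T\Z^d$-ergodic Gibbs measure at $\lambda_{\rm c}$, and let $f$ be the probability that $0$ is void. Averaging Proposition~\ref{prop:order} over $j$ and using the ergodic theorem gives $f(1-f)\le2\zeta$. Thus $f\le4\zeta$ or $f\ge1-4\zeta$. In the second case the intensity is at most $C\zeta$, since a cube contains at most $CT^d$ points.

Next, take an $\R^d$-ergodic Gibbs measure at $\lambda_{\rm c}$ whose intensity $\rho$ exceeds this value $C\zeta$. Its average over the orthogonal group is an invariant Gibbs measure, under which the empirical density equals $\rho$ almost surely. Almost all of its $T\Z^d$-ergodic components therefore have $f\le4\zeta$. By~\eqref{eq:void},
\[
 \rho/\rho^*\ge1-4\zeta-\eta/2\ge1-\eta .
\]
Since $C\zeta\le e^{-c_1\beta/4}$ for large $\beta$, every ergodic Gibbs measure at $\lambda_{\rm c}$ is dilute or dense, with $c=c_1/4$. The ergodic components of $\nu$ have mean intensity $\rho^*/2$, so both kinds occur. This proves (iii).

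It follows that $p'(\lambda_{\rm c}-)\le\beta e^{-c\beta}$ and $p'(\lambda_{\rm c}+)\ge\beta(1-\eta)\rho^*$. Statements (i) and (ii) now follow from the convexity of $p$.\qed

\appendix
\section{Proof of the exchange Lemma~\ref{lem:exchange}}\label{app:exchange}

A \emph{pattern} is a pair of points at distance $2$. If $d=2$, three consecutive vertices of a regular hexagon of side $2$ also count as a pattern. We show that some pattern fits at every exposed point, and that $Y$ contains every pattern approximately.

\subsection{A pattern fits at an exposed point}

We claim that there are $M\ge3$ and $\sigma\in(0,1)$ with the following property. For every $M$-exposed point $x$ of a packing $X$, there are $\xi\subset X\cap B(x,3)$ and a pattern $\Pi$ such that
\begin{equation}\label{eq:fit}
 \#\Pi=\#\xi+1,\qquad \B_\sigma(\Pi)\subset\B_2(\xi)\setminus\B_2(X\setminus\xi).
\end{equation}

Suppose not. Then for each $m\ge3$ there is a packing $X_m\ni0$, disjoint from $B(me_d,m)$, for which~\eqref{eq:fit} fails at $x=0$ with $\sigma=1/m$. A subsequence converges locally to a packing $X\ni0$ contained in the half-space $\{x_d\le0\}$. It suffices to find $\xi\subset X\cap B(0,3)$ and a pattern $\Pi$ with $\#\Pi=\#\xi+1$ and
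\begin{equation}\label{eq:strict}
 \dist(y,\xi)<2<\dist(y,X\setminus\xi)\qquad\text{for all }y\in\Pi .
\end{equation}
Indeed, these inequalities persist with a fixed margin along the subsequence, which is a contradiction.

\medbreak
\emph{Case 1: there is a unit vector $v\perp e_d$ with $-2v\notin X$.} This always holds for $d\ge3$, since $X$ is locally finite. Let $y_\alpha=2(v\sin\alpha+e_d\cos\alpha)$. For $|\alpha|\le\pi/6$ and $x'\in X\setminus\{0\}$,
\[
 |y_\alpha-x'|^2\ge4+|x'|^2-4\sin\alpha\,(v\cdot x')\ge4+|x'|\,(|x'|-2)\ge4 .
\]
Equality throughout requires $\alpha=\pm\pi/6$ and $x'=\pm2v$, with the same sign. Hence $\dist(y_\alpha,X\setminus\{0\})>2$ on an open interval of angles containing $[-\pi/6,\pi/6)$. This interval contains two angles that differ by $\pi/3$, and the corresponding points are at distance $2$. Translate this pair slightly towards the origin, along its bisector. It then satisfies~\eqref{eq:strict} with $\xi=\{0\}$.

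\medbreak
\emph{Case 2: $d=2$ and $(\pm2,0)\in X$.} If $(4,0)\notin X$, apply Case 1 at the point $(2,0)$. Otherwise $X$ contains $(-2,0)$, $(0,0)$, $(2,0)$ and $(4,0)$. Take
\[
 \xi=\{(0,0),(2,0)\},\qquad \Pi=\big\{(1-\sqrt3,\tfrac85),\ (1,\tfrac35),\ (1+\sqrt3,\tfrac85)\big\}.
\]
This is a pattern. The squared distances from its points to $\xi$ are at most $(\sqrt3-1)^2+\frac{64}{25}<4$. Their squared distances to $(-2,0)$ and $(4,0)$ are at least $(3-\sqrt3)^2+\frac{64}{25}>4$.

Let $x'$ be any other point of $X$. If $x'_1\in[-3,5]$, then $x'$ is within horizontal distance $1$ of one of the four points above. So $x'_2\le-\sqrt3$, and $\dist(x',\Pi)\ge\sqrt3+\frac35>2$. If $x'_1\notin[-3,5]$, then $\dist(x',\Pi)\ge4-\sqrt3>2$. Thus~\eqref{eq:strict} holds, and the claim is proved.

\subsection{The random packing contains the patterns}

Let $\rho(Y)=\rho^*/2$ and let $\Delta(Y)$ be small. Call $y\in Y$ \emph{good} if each pattern has a congruent copy in $B(y,5)$ all of whose points belong to $\B_{\sigma/2}(Y)$. We show that the good points have intensity at least $c$.

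Suppose $d\ge3$. Let $Y'$ be the set of points of $Y$ at distance at least $2+\sigma$ from all others. Every point of $Y\setminus Y'$ is good. With $s=2/(2+\sigma)$, the set $sY'$ is an invariant random packing, so the first part of Lemma~\ref{lem:porous} gives
\[
 \rho(Y')\le s^d\rho^*\,\theta_3(Y).
\]
By the second part, $\theta_3(Y)\to\frac12$ as $\Delta(Y)\to0$. For small $\Delta_0$, the good points therefore have intensity at least $(1-s^d)\rho^*/4$.

Suppose $d=2$, so that $1/\rho^*=2\sqrt3$. We use L. Fejes T\'oth's local form of Thue's theorem~\cite{FT}. In any planar packing, the part of the Voronoi cell of $y$ within distance $2/\sqrt3$ of $y$ has area at least $2\sqrt3$. Equality holds only if $y$ has six neighbours at distance $2$, which then form a regular hexagon. The same statements hold a fortiori for the area $A(y)$ of the part of the cell in $B(y,2)$. This area depends continuously on the packing. By compactness, $y$ is good whenever $A(y)\le2\sqrt3+c$. The Palm mean of $A$ is
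\[
 \theta_2(Y)/\rho(Y)=2\sqrt3+2\Delta(Y)/\rho^* .
\]
By Markov's inequality, at least half of the points are good when $\Delta_0$ is small.

In both cases $B(0,1)$, which contains at most one point of $Y$, contains a good point with probability at least $c$. Fix a pattern. Choose finitely many congruent copies of it such that every copy in $B(0,6)$ is, point by point, within $\sigma/2$ of one of them. For at least one of these copies $\Pi$, we have $\Pi\subset\B_\sigma(Y)$ with probability at least some $c_0=c_0(d)>0$. By invariance, the same holds for every congruent copy.

Apply this to the pattern in~\eqref{eq:fit}. On the event $\Pi\subset\B_\sigma(Y)$, pick one point of $Y$ in each of the disjoint balls $B(y,\sigma)$, $y\in\Pi$. These points form a set $\xi'$ such that $(\xi,\xi')$ is an exchange at $x$.\qed

\end{document}
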